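\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newenvironment{proof}{\noindent {\sc Proof:}}{$\Box$ \vspace{2 ex}}
\newcommand{\abg}{(\vec{\alpha},\vec{\beta},\gamma)}
\newcommand{\U}{\mathcal{U}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\osc}{\mathrm{osc}}

\begin{document}

\begin{center}
Cutoff and RSK Shape after Iterations of $(\alpha,\beta,\gamma)$ Shuffles
\end{center}

\begin{center}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that every nondegenerate $\abg$ shuffle has a total variation cutoff whose window stays bounded as the number of cards grows. The estimate is uniform in the parameters, and the bounded window is new even for biased riffle shuffles. We locate the cutoff for large classes of parameters, and find the limit profile of the RSK shape for all parameters.
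\end{abstract}

Keywords: Card shuffling, cutoff phenomenon, oriented paintbox, RSK correspondence.

\section{Introduction}

A riffle shuffle cuts a deck of $n$ cards into piles and interleaves them uniformly at random. In the $\abg$ shuffles of Fulman \cite{F}, the pile sizes are multinomial with probabilities $\ldots,\beta_2,\beta_1,\gamma,\alpha_1,\alpha_2,\ldots$. Before the interleaving, the $\beta$ piles are reversed and the $\gamma$ pile is put in random order. For real $s\geq 1$ and integers $r\geq 2$ let
\[ \phi(s)=\sum_i\alpha_i^s+\sum_i\beta_i^s,\qquad \tilde p_r=\sum_i\alpha_i^r+(-1)^{r+1}\sum_i\beta_i^r. \]
Theorem 13 of \cite{F} expresses the law of the Robinson-Schensted-Knuth (RSK) shape by extended Schur functions. Theorem 14 bounds the separation distance after $k$ shuffles, and hence the total variation distance $d_k$, by ${n\choose 2}\phi(2)^k$. Our purpose is to turn these two theorems into sharp statements about mixing.

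Several special cases are well understood. Bayer and Diaconis \cite{BD} found the cutoff for equal unreversed piles, and Diaconis, Fill and Pitman \cite{DFP} treated one ordered pile together with one random pile. For biased riffle shuffles ($\vec\beta=0$, $\gamma=0$, finitely many piles), separation distance is studied in \cite{ADS}. Total variation is harder. Sellke \cite{Se}, confirming a conjecture of Lalley \cite{La}, determined the mixing time up to an error $o(\log n)$. Sellke, Shi and Wang \cite{SSW} extended this, with the same precision, to cuts which are not multinomial. Reversed piles occur in the shelf shufflers of \cite{DFH}. Chen and Ottolini \cite{CO} proved cutoff in the symmetric case. Tripathi \cite{Tr} treated one pass through an asymmetric machine with many shelves, and asked how many passes through an asymmetric machine with one shelf are needed. As far as we know, a bounded total variation window has been established only for shuffles with a sufficient statistic of low dimension, and cutoff itself was open for general parameters.

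Section \ref{back} gives background. Section \ref{sizes} contains the main idea: if a shuffled deck is not almost singular to a random one, then in smaller decks the squared Hellinger distance from uniform falls off faster than linearly in the number of cards. Section \ref{cutoff} deduces our main result,
\[ d_{k+j}\leq \frac{K\,\phi(2)^{j/8}}{(1-d_k)^2}, \]
valid for all $n,k,j$ and all parameters, with $K$ an absolute constant. Thus the window is $O(1+1/\log(1/\phi(2)))$, and no better bound in terms of $\phi(2)$ is possible. Even when the parameters vary arbitrarily with $n$, there is cutoff as soon as the mixing time tends to infinity.

Section \ref{location} locates the cutoff for fixed parameters. Let $p_{\max}$ be the largest of the $\alpha_i,\beta_i$, define $\theta(s)$ by $\phi(\theta(s))=\phi(s)^2$, and set
\begin{equation}\label{constants}
C(s)=\frac{2s-1+\theta(s)}{4\log(1/\phi(s))},\qquad \tilde C=\frac{1}{\log(1/p_{\max})}.
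\end{equation}
We show that the mixing time is $\max(C(r),\tilde C)\log n+O(\log\log n)$, with $r=2$ if $\vec\alpha$ or $\vec\beta$ vanishes and $r=3$ if $|\tilde p_2|<\tilde p_3$. The error is $O(1)$ when $C(r)>\tilde C$. The case $r=2$ contains and sharpens Sellke's theorem. We also answer Tripathi's question for every value of the bias. In the range $\tilde p_3\leq|\tilde p_2|<\phi(2)$ the window is still bounded, but in general we obtain only upper and lower bounds for its location.

Section \ref{shape} shows that, uniformly in all parameters and in $k$, the distance of the RSK shape from Plancherel measure is $\mathrm{erf}(\tau/\sqrt 8)+o(1)$, where $\tau^2=\sum_{r\geq2}n^r\tilde p_r^{\,2k}/r$.

\section{Background}\label{back}

An iterate of an $\abg$ shuffle need not be an $\abg$ shuffle, so we work in a larger class, due to Jacka and Warren \cite{JW} and Gnedin and Olshanski \cite{GO}. An {\it oriented paintbox} $\nu$ is a finite or countable family of disjoint open intervals $I_a\subseteq(0,1)$, called piles, with lengths $p_a$ and signs $\epsilon_a=\pm1$. We put $\phi(s)=\sum_a p_a^s$ and $\tilde p_r=\sum_a\epsilon_a^{r-1}p_a^r$ for $r\geq2$.

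Give cards $1,\ldots,n$ labels $u_1,\ldots,u_n\in[0,1]$. List the cards by increasing label, except that the cards with labels in one pile are listed in increasing or decreasing order according to its sign. Cards with equal labels outside the piles are listed in increasing order. For independent uniform labels the list is a random permutation, whose law we call $Q_{\nu,n}$. The empty paintbox gives the uniform law $P_n$. Negative piles of lengths $\ldots,\beta_2,\beta_1$, a gap of length $\gamma$, and positive piles of lengths $\alpha_1,\alpha_2,\ldots$ give the inverse of an $\abg$ shuffle. Inversion changes neither the distance to uniform nor the RSK shape.

The relative order of a set of cards depends only on their labels, and is given by the same rule. In particular the total variation distance $\|Q_{\nu,n}-P_n\|$ is nondecreasing in $n$.

The positions occupied by the $N_a$ cards of pile $a$ form an interval $B_a$, called a block. A card outside the piles is a block by itself. Given the unordered set of labels, the list is uniform among those which are monotone in the prescribed direction on each block. We regard $F_{\nu,n}=n!\,Q_{\nu,n}$ as a probability density on $[0,1]^n$, evaluating it at the relative order of the coordinates.

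The mirror image of a paintbox is obtained by reflecting $[0,1]$ and changing all signs. This reverses the list. Let $\nu*\nu'$ be obtained by replacing each positive pile of $\nu$ by a scaled copy of $\nu'$, and each negative pile by a scaled copy of its mirror image. Part 2 of the next lemma is the composition rule of \cite[Proposition 1]{F}.

\begin{lemma}\label{product}
\begin{enumerate}
\item If $\nu''$ is obtained from $\nu$ by replacing each pile $I_a$ by a scaled copy of a paintbox $\nu_a$, then
\[ F_{\nu'',n}(x)=E\prod_a F_{\nu_a,N_a}(x_{B_a}), \]
where the expectation is over the blocks of $\nu$.
\item $Q_{\nu*\nu',n}$ is the law of $\sigma'\sigma$, where $\sigma,\sigma'$ are independent with laws $Q_{\nu,n},Q_{\nu',n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given the blocks of $\nu$, the sets of cards in them form a uniform ordered set partition, and the orders inside them are independent with laws $Q_{\nu_a,N_a}$. This gives part 1. For part 2, give the cards of the list $\sigma'$ fresh labels and relist them by the rule of $\nu$, with position in $\sigma'$ playing the role of card number. The result has the law of $\sigma'\sigma$. In it the cards of pile $a$ appear in the order $\sigma'$ or its reverse, as they do for $\nu*\nu'$.
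\end{proof}

Thus $k$ shuffles correspond to $\nu^k=\nu*\cdots*\nu$. Its piles $I_w$ are indexed by words $w$ of length $|w|=k$. Lengths and signs multiply, and $I_{wa}\subseteq I_w$. Passing from $\nu$ to $\nu^k$ replaces $\phi(s)$ and $\tilde p_r$ by their $k$th powers. Write
\[ F_{k,n}=F_{\nu^k,n},\qquad d_k(n)=\tfrac12\int|F_{k,n}-1|,\qquad h_k(n)=1-\int\sqrt{F_{k,n}}. \]
One has $d_k^2\leq 2h_k$. Both $d$ and $h$ are convex in the density and subadditive on products, so Lemma \ref{product} applied to $\nu^j*\nu^k$ gives
\begin{equation}\label{subadd}
d_{k+j}(n)\leq\sum_{|w|=j}E\,d_k(N_w),\qquad h_{k+j}(n)\leq\sum_{|w|=j}E\,h_k(N_w),
\end{equation}
where $N_w$ is binomial$(n,p_w)$. The mixing time is $t(\varepsilon)=\min\{k:d_k(n)\leq\varepsilon\}$.

Finally we recall the Hoeffding decomposition \cite{H,ES}. A square integrable function $G$ of independent variables is an orthogonal sum $\sum_T G_T$, where $G_T$ depends only on the variables in $T$ and has mean zero in each of them. The terms with $|T|=j$ form the part of degree $j$. If $G^{(i)}$ is obtained by resampling the $i$th variable, then
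\begin{equation}\label{efron}
\sum_iE(G-G^{(i)})^2=2\sum_T|T|\,EG_T^2.
\end{equation}
Suppose that each variable is replaced by a bin of $b$ independent copies, and $G$ is averaged over all {\it transversals}, that is, choices of one variable from each bin. Then $G_T$ becomes an average of $b^{|T|}$ orthogonal terms, so the variance of the part of degree $j$ is divided by $b^j$.

\section{Decks of Different Sizes}\label{sizes}

In this section and the next, $K$ denotes an absolute constant which may change from line to line. For a paintbox $\nu$ put
\[ \Delta(m)=\int\frac{(F_{\nu,m}-1)^2}{F_{\nu,m}+1}\leq 2. \]
This is at least $\int(\sqrt{F_{\nu,m}}-1)^2$. A deck of $n$ cards contains about $n/m$ independent decks of $m$ cards, which suggests a bound for $\Delta(m)$ of order $m/n$. The point of the following theorem is that the exponent is larger than $1$.

\begin{theorem}\label{compare}
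Let $\nu$ be any oriented paintbox, let $1\leq m\leq n$, and put $\omega=1-\|Q_{\nu,n}-P_n\|$. Then
\[ \Delta(m)\leq K\omega^{-4}(m/n)^{5/4}. \]
\end{theorem}

\begin{proof}
We may assume that $n\geq 8m$ and $\Delta=\Delta(m)>0$. Put $b=\lfloor\sqrt{n/(2m)}\rfloor\geq2$ and $D=b^2\Delta$. It suffices to show that $D\leq K\omega^{-4}b^{-1/2}$.

We use only the first $n_0=b((b+1)m-1)\leq n$ cards. Write $Q$ and $P$ for the experiments in which their labels are read through $\nu$ and through the empty paintbox. Any event $A$ which depends only on the list satisfies
\begin{equation}\label{overlap}
Q(A)\geq\omega-P(A^c).
\end{equation}

{\it Step 1: A test statistic.} On lists of $m$ cards let $\Phi=(F_{\nu,m}-1)/(F_{\nu,m}+1)$. Then
\[ |\Phi|\leq1,\qquad E_Q\Phi-E_P\Phi=\Delta,\qquad E_Q\Phi^2+E_P\Phi^2=\Delta. \]
Divide cards $1,\ldots,n_0$ into consecutive bins of size $b$. For $0\leq s<bm$, let $\Psi_s$ be the average of $\Phi$ over the relative orders of all transversals of the window of bins $s+1,\ldots,s+m$. Set
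\[ S=\frac bm\sum_{s=0}^{bm-1}\Psi_s. \]
This is a function of the list, and $E_QS-E_PS=D$. Call a card inner if its bin has number between $m$ and $bm$. Such a bin occurs exactly once in each of the $m$ places of a window. At least a third of the cards are inner, and fewer than $2bm$ are not.

{\it Step 2: Its decomposition.} Work under either $P$ or $Q$, and view $\Phi$ and $S$ as functions of the labels $U_i$. Let $v_j$ be the variance of the part of $\Phi$ of degree $j$, so that $\sum_j v_j\leq\Delta$. For every $u\in[0,1]$ define
\[ g(u)=\frac1m\sum_{j=1}^m E\,\Phi(U_1,\ldots,U_{j-1},u,U_{j+1},\ldots,U_m)-E\Phi. \]
The term of degree one in $S$ belonging to card $i$ is $\frac1m\sum_j\Phi_{\{j\}}(U_i)$, summed over the places $j$ in which its bin occurs. For an inner card this is $g(U_i)$. For any card its variance is at most $v_1/m$, by Cauchy-Schwarz. Write
\[ S=ES+G+R,\qquad G=\sum_{i\ \mathrm{inner}}g(U_i), \]
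and let $R_j$ be the part of $R$ of degree $j$. Then $ER_1^2\leq2bv_1$. Since $\Psi_s$ and $\Psi_{s'}$ are independent for $|s-s'|\geq m$, for $j\geq2$ we have
\[ ER_j^2\leq (b/m)^2\cdot 2bm^2\cdot b^{-j}v_j=2b^{3-j}v_j. \]
As $jb^{2-j}\leq2$ for $j\geq2$, under both $P$ and $Q$
\begin{equation}\label{remainder}
ER^2\leq\sum_j j\,ER_j^2\leq4b\Delta=4D/b.
\end{equation}
Under $P$ the list is independent of the unordered set of labels. So $\Phi$ is uncorrelated with $\sum_j\varphi(U_j)$ for every bounded $\varphi$, which says that $g=0$ almost everywhere. Thus $G=0$ under $P$. Under $Q$ it need not vanish.

{\it Step 3: Under $Q$ the function $g$ is uniformly small.} Let $\osc_i$ be the difference between the largest and smallest values of $S$ on the $n_0$ lists obtained by moving card $i$. Put $\mathcal E=n_0^{-1}\sum_i\osc_i^2$, again a function of the list.

Under $P$, condition on the order of the cards other than $i$, and let $S_1,\ldots,S_{n_0}$ be the possible values of $S$. The positions of card $i$ before and after its label is resampled equal any given pair of distinct positions with probability $1/(n_0(n_0+1))$. Also $\sum_{x,y}(S_x-S_y)^2\geq n_0\,\osc_i^2$. Hence $E_P(S-S^{(i)})^2\geq E_P\,\osc_i^2/(2n_0)$, and (\ref{efron}) and (\ref{remainder}) give $E_P\mathcal E\leq16D/b$. By Markov's inequality and (\ref{overlap}),
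\[ Q(A)\geq\omega/2,\qquad\mbox{where } A=\{\mathcal E\leq32D/(b\omega)\}. \]

Now work under $Q$. Fix $u,u'\in[0,1]$ and let $\delta=g(u)-g(u')$. For an inner card $i$, let $Z_i$ be the value of $S$ with $U_i$ set to $u$, minus its value with $U_i$ set to $u'$. Changing a label moves only that card, so $|Z_i|\leq\osc_i$. On the other hand $Z_i$ is the mean of $m$ terms, one for each window containing $i$. Each term is the average, over the transversals of the other $m-1$ bins, of a function bounded by $2$. Therefore $EZ_i=\delta$ and $\mathrm{Var}\,Z_i\leq4/b$. Averaging $\delta^2\leq2Z_i^2+2(Z_i-\delta)^2$ over the inner cards gives
\[ \delta^2\leq6\mathcal E+2V,\qquad\mbox{where } V\geq0,\quad E_QV\leq4/b. \]
Taking the expectation conditional on $A$ yields $\delta^2\leq(192D+16)/(b\omega)$. Since $g$ has mean zero and $u,u'$ are arbitrary,
\[ \sup|g|\leq L:=14\sqrt{\frac{1+D}{b\omega}}. \]

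{\it Step 4: Conclusion.} By (\ref{remainder}), the event $|R|>L$ has probability at most $\omega/4$ under both laws. Under $P$ we have $S-E_PS=R$, so (\ref{overlap}) gives $Q(|S-E_PS|\leq L)\geq3\omega/4$. Under $Q$ we have $S-E_PS=D+G+R$. It follows that
\begin{equation}\label{small}
Q(|D+G|\leq2L)\geq\omega/2.
\end{equation}
Let $\tau^2=\mathrm{Var}_Q\,G$. The summands of $G$ are independent, centered and bounded by $L$. If $\tau>0$, the Berry-Esseen theorem bounds the left side of (\ref{small}) by $KL/\tau$. So in any case $\tau\leq KL/\omega$. Chebyshev's inequality and (\ref{small}) now give
\[ D\leq2L+\tau\sqrt{2/\omega}\leq y\sqrt{1+D},\qquad y=K\omega^{-2}b^{-1/2}. \]
Hence $D\leq y+y^2\leq K\omega^{-4}b^{-1/2}$.
\end{proof}

\section{Cutoff for all $(\alpha,\beta,\gamma)$ Shuffles}\label{cutoff}

We can now prove the main result.

\begin{theorem}\label{main}
There is an absolute constant $K$ such that for every oriented paintbox, and in particular for every $\abg$ shuffle,
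\[ d_{k+j}(n)\leq\frac{K\,\phi(2)^{j/8}}{(1-d_k(n))^2}\qquad\mbox{for all } n,j\geq1,\ k\geq0. \]
\end{theorem}

\begin{proof}
Let $\omega=1-d_k(n)$. Theorem \ref{compare} applied to $\nu^k$ gives $h_k(m)\leq K\omega^{-4}(m/n)^{5/4}$ for $m\leq n$. Also $h_k(0)=h_k(1)=0$. If $N$ is binomial$(n,p)$, H\"older's inequality gives
\[ E[N^{5/4};N\geq2]\leq(EN)^{3/4}\bigl(2E[N(N-1)]\bigr)^{1/4}\leq2(np)^{5/4}. \]
Thus by (\ref{subadd}),
\[ d_{k+j}(n)^2\leq2h_{k+j}(n)\leq K\omega^{-4}\sum_{|w|=j}p_w^{5/4}=K\omega^{-4}\phi(5/4)^j. \]
Finally $\phi(5/4)\leq\phi(1)^{3/4}\phi(2)^{1/4}\leq\phi(2)^{1/4}$.
\end{proof}

If $\phi(2)=0$ one shuffle mixes the deck, and if $\phi(2)=1$ the shuffle is deterministic. We call the other cases nondegenerate.

\begin{cor}\label{window}
For a nondegenerate shuffle let $\psi=\log(1/\phi(2))$.
\begin{enumerate}
\item For all $n$ and $0<\varepsilon\leq1/2$,
\[ t(\varepsilon)-t(1-\varepsilon)\leq1+K\log(1/\varepsilon)/\psi. \]
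\item For $0<\varepsilon<1$ and all $n$ beyond a bound depending only on $\varepsilon$,
\[ \frac{\log(n/\log n)}{\psi}\leq\tilde C\log\frac{n}{\log n}\leq t(\varepsilon)\leq1+\frac{\log(n^2/\varepsilon)}{\psi}. \]
\item Let the parameters depend on $n$ in any way. If $t(1/2)\to\infty$, then $t(\varepsilon)/t(1-\varepsilon)\to1$ for every $0<\varepsilon<1$.
\end{enumerate}
\end{cor}

\begin{proof}
For part 1, take $k=t(1-\varepsilon)$ in Theorem \ref{main}.

Part 2 uses known arguments. The list is uniform if no two cards share a pile, which gives Fulman's bound $d_k\leq{n\choose2}\phi(2)^k$ and the last inequality. The first inequality holds since $\phi(2)\leq p_{\max}$. The middle one is the long run obstruction of \cite{La,Se}. If $np_{\max}^k\geq\log n$, then with probability at least $1-4/\log n$ a given longest pile of $\nu^k$ has at least $l=\lceil\frac12\log n\rceil$ cards. A uniform list has a monotone run of length $l$ with probability at most $2n/l!\to0$.

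In part 3, the last inequality of part 2 forces $(\log n)/\psi\to\infty$. The bound of part 1 is then negligible compared with the lower bound of part 2.
\end{proof}

{\bf Example 1} Take one positive pile of length $a$ at the right end, so that $\gamma=1-a$. Let $N$ be binomial$(n,a^k)$. After $k$ shuffles the list is uniform if $N\leq1$, and its last two entries increase if $N\geq2$. Hence
\[ \tfrac12\Pr(N\geq2)\leq d_k\leq\Pr(N\geq2). \]
For large $n$, the distance stays away from $0$ and $1$ while $1\leq na^k\leq e$, a range of about $2/\psi$ steps. So the order $1/\psi$ in part 1 cannot be improved.

\section{Location of the Cutoff}\label{location}

Here the paintbox is fixed and nondegenerate, and constants may depend on it. The numbers $C(s)$ and $\tilde C$ are given by (\ref{constants}). Note that $\theta(s)\geq2s-1$, since $\phi(s)^2\leq\phi(1)\phi(2s-1)$. Call $s\in[2,3]$ {\it admissible} if $|\tilde p_2|\leq\phi(s)$, with strict inequality when $s=3$. The value $s=2$ is always admissible. Fix an admissible $s$, on which constants may also depend, and put $\rho=\phi(s)$.

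The first lemma records the cancellation between piles of opposite signs.

\begin{lemma}\label{few}
For all $j\geq0$ and $r\geq2$, one has $d_j(r)\leq Kr^4\rho^j$.
\end{lemma}

\begin{proof}
Two cards are in uniform order unless they share a pile, so $d_j(2)=|\tilde p_2|^j/2$. By (\ref{subadd}), $d_{j+1}(3)\leq\phi(3)d_j(3)+3d_j(2)$. Both $\phi(3)$ and $|\tilde p_2|$ are at most $\rho$, and one of them is smaller. Hence $d_j(3)\leq K_1\rho^j$.

Choose $K_2\geq1$ with $6+4K_1+K_2\phi(4)\leq K_2\rho$. We show by induction on $j$ that $d_j(r)\leq K_2{r\choose4}\rho^j$ for all $r\geq4$. This is clear for $j=0$. Since $\sum_aE{N_a\choose i}=\phi(i){r\choose i}$, (\ref{subadd}) gives
\[ d_{j+1}(r)\leq\rho^j\left[{r\choose2}+K_1{r\choose3}+K_2\phi(4){r\choose4}\right]\leq K_2{r\choose4}\rho^{j+1}. \]
\end{proof}

From now on we stretch $[0,1]$ to $[0,n]$, so that $I_u$ has length $\ell_u=np_u$. For $H\geq1$, let $\U(H)$ be the set of words $u$ with $\ell_u\leq H$ whose proper prefixes $v$ all have $\ell_v>H$. Their intervals are disjoint. For $H\geq n$ the only such word is the empty one, and for $H\leq n$
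\begin{equation}\label{depth}
|u|\leq1+\tilde C\log(n/H)\qquad(u\in\U(H)).
\end{equation}
Write $u\succeq z$ if $z$ is a prefix of $u$.

\begin{lemma}\label{tree}
Fix $t>1$. If $1\leq H\leq H'$ and $z\in\U(H')$, then
\[ \sum_{u\in\U(H),\,u\succeq z}\ell_u\,\phi(t)^{-|u|}\leq K(H'/H)^{t-1}\ell_z\,\phi(t)^{-|z|}. \]
\end{lemma}

\begin{proof}
If $\ell_z\leq H$ the only term is $u=z$. Otherwise group the words $u$ by their longest proper prefix $v$. The sum is at most $\phi(t)^{-1}\sum\ell_v\phi(t)^{-|v|}$, over $v\succeq z$ with $\ell_v>H$. Extend $z$ by independent letters with law $p_a^t/\phi(t)$. The resulting path passes through $v$ with probability $(\ell_v/\ell_z)^t\phi(t)^{|z|-|v|}$. So the sum over $v$ is $\ell_z^t\phi(t)^{-|z|}$ times the expected sum of $\ell_v^{1-t}$ along the part of the path with $\ell_v>H$. Each step multiplies $\ell_v$ by at most $p_{\max}<1$, so this last sum is at most $KH^{1-t}$. Now use $\ell_z\leq H'$.
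\end{proof}

Let $q_g(x)=e^{-x}x^g/g!$, and give $u\in\U(1)$ the weight $W_u=\ell_u\rho^{k-|u|}$. Define
\[ \Sigma=\sup\ \sum_{g\geq0}\Bigl(\sum_uW_u\,q_g(\mathrm{dist}(x,I_u))\Bigr)^2. \]
The inner sum is over the $u\in\U(1)$ whose intervals lie on one given side of $x$. The supremum is over $x\in[0,n]$ and both sides.

\begin{lemma}\label{onebody}
Let $\bar C=\max(C(s),\tilde C)$. Then $\Sigma\leq K\rho^{2(k-\bar C\log n)}$ if $C(s)\neq\tilde C$. If $C(s)=\tilde C$, this holds with an extra factor $\log n$.
\end{lemma}

\begin{proof}
Fix $x$ and a side. Let $J_i$ be the interval of points on that side whose distance from $x$ lies in $[i^2,(i+1)^2)$. Let $T_i$ be the total weight of the $u$ whose nearer endpoint is in $J_i$. We have
\[ q_g(y)q_g(y')=e^{-(\sqrt y-\sqrt{y'})^2}q_g(\sqrt{yy'})^2,\qquad \sum_gq_g(z)^2\leq\max_gq_g(z)\leq\frac{K}{\sqrt{1+z}}. \]
So if $\lfloor\sqrt y\rfloor=i$ and $\lfloor\sqrt{y'}\rfloor=i'$, then
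\[ \sum_gq_g(y)q_g(y')\leq\frac{Ke^{-|i-i'|}}{\sqrt{(i+1)(i'+1)}}. \]
It therefore suffices to bound $\sum_iT_i^2/(i+1)$.

Consider the terms with $H\leq i+1<2H$, where $H\leq2\sqrt n$ is a power of $2$. Here $H\leq|J_i|\leq4H$. By Lemma \ref{tree} with $t=s$, the total weight inside $I_v$ is at most $KH^{s-1}\ell_v\rho^{k-|v|}$ for $v\in\U(H)$. The $v\in\U(H)$ whose closed intervals meet $J_i$ have total length at most $6H$. By Cauchy-Schwarz,
\[ \frac{T_i^2}{i+1}\leq KH^{2s-2}\sum_{v\ \mathrm{meeting}\ J_i}\ell_v\,\rho^{2(k-|v|)}. \]
Each $v$ meets at most three of these $J_i$. Group the $v$ by their prefixes $z\in\U(H^2)$. The $z$ which occur come within $4H^2$ of $x$, so their total length is at most $KH^2$. Since $\rho^2=\phi(\theta)$ for $\theta=\theta(s)$, Lemma \ref{tree} and (\ref{depth}) bound the terms under consideration by
\begin{align*}
KH^{2s-2}H^{\theta-1}\sum_z\ell_z\,\rho^{2(k-|z|)}
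&\leq KH^{2s-1+\theta}\rho^{2(k-\tilde C\log(n/H^2))}\\
&=K\rho^{2(k-C(s)\log H^2-\tilde C\log(n/H^2))}.
\end{align*}
As $H$ runs over powers of $2$, these bounds form a geometric progression with $O(\log n)$ terms. Its ratio is $1$ only if $C(s)=\tilde C$.
\end{proof}

Like Sellke's \cite{Se}, our upper bound is a second moment argument which iterates an estimate for a single block. It needs no truncation, so it also bounds the chi-square distance.

\begin{theorem}\label{upper}
Let $s$ be admissible and $\bar C=\max(C(s),\tilde C)$. If $C(s)\neq\tilde C$, then for all sufficiently large $c$ and all $k\geq\bar C\log n+c$,
\[ 4d_k(n)^2\leq\int(F_{k,n}-1)^2\leq K\phi(s)^{2c}. \]
If $C(s)=\tilde C$, the same holds for $k\geq\bar C\log n+K\log\log n+c$.
\end{theorem}

\begin{proof}
By (\ref{depth}) all words in $\U(1)$ have length at most $k$. So $\nu^k$ is obtained by placing $\nu^{k-|u|}$ or its mirror image in $I_u$ for each $u\in\U(1)$. Lemma \ref{product} gives $F_{k,n}=E\prod_u(1+G_u)$, where $G_u$ is a function of mean zero of the coordinates in $B_u$, which vanishes if $N_u\leq1$. A function $G$ of the relative order of $r$ coordinates satisfies $\|G\|_2\leq\sqrt{r!}\,\|G\|_1$. Thus if $N_u=r\geq2$, Lemma \ref{few} and $\ell_u\leq1$ give
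\begin{equation}\label{weight}
q_r(\ell_u)\|G_u\|_2\leq a_rW_u,\qquad a_r=Kr^4/\sqrt{r!}.
\end{equation}

Expand the product and collect terms according to the positions of the blocks used. Then $F_{k,n}-1=\sum_\B Y_\B$, where $\B$ runs over nonempty collections of disjoint intervals of $\{1,\ldots,n\}$, each of size at least $2$. Let $|\B|$ be the number of positions covered. The function $Y_\B$ depends only on these coordinates, and integrates to zero over those of any one interval of $\B$. Hence $Y_\B$ and $Y_{\B'}$ are orthogonal unless every interval of each collection meets an interval of the other. Denote this relation by $\B\sim\B'$. At most $r|\B|$ intervals of size $r$ meet $\B$, so
\[ \sum_{\B'\sim\B}2^{-|\B'|}\leq\exp\Bigl(|\B|\sum_{r\geq2}r2^{-r}\Bigr)=e^{3|\B|/2}. \]
Using $2\|Y_\B\|_2\|Y_{\B'}\|_2\leq2^{|\B|-|\B'|}\|Y_\B\|_2^2+2^{|\B'|-|\B|}\|Y_{\B'}\|_2^2$ and $2e^{3/2}<9$, we obtain
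\begin{equation}\label{schur}
\int(F_{k,n}-1)^2\leq\sum_\B9^{|\B|}\|Y_\B\|_2^2.
\end{equation}

Suppose $\B$ has intervals of sizes $r_1,\ldots,r_l$ from left to right, with $g_0,\ldots,g_l$ positions before, between and after them. Let $u_1,\ldots,u_l\in\U(1)$ be ordered from left to right, and let $x_0,\ldots,x_l$ be the lengths of the gaps which their intervals leave in $[0,n]$. Multinomial counts are Poisson counts conditioned on their sum. So the intervals of $\B$ are the blocks of $u_1,\ldots,u_l$ with probability
\[ \frac{1}{q_n(n)}\prod_{j=1}^lq_{r_j}(\ell_{u_j})\prod_{j=0}^lq_{g_j}(x_j). \]
By (\ref{weight}),
\[ \|Y_\B\|_2\leq\frac{a_{r_1}\cdots a_{r_l}}{q_n(n)}\sum_{u_1,\ldots,u_l}\ \prod_{j=1}^lW_{u_j}\prod_{j=0}^lq_{g_j}(x_j). \]
Let $g_i$ be a largest gap. Then $n\leq(|\B|+l+1)(g_i+1)$, and Stirling's formula gives
\[ \Bigl(\frac{\sup_xq_{g_i}(x)}{q_n(n)}\Bigr)^2\leq\frac{Kn}{g_i+1}\leq K2^{|\B|}. \]
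Remove this factor and drop the constraint between $u_i$ and $u_{i+1}$. The sum factors into a chain $u_1,\ldots,u_i$ starting at $0$ and a chain $u_l,\ldots,u_{i+1}$ starting at $n$.

The square of a chain with $j$ words, summed over its $j$ gap sizes, is at most $\Sigma^j$. To see this, write the square as a double sum. The sum over the last gap size and the last word of each copy is at most $\Sigma$ by Cauchy-Schwarz, and one continues by induction. Given $i$ and the $r_j$, the collection $\B$ is determined by the gaps other than $g_i$. Hence (\ref{schur}) is at most
\[ K\sum_{l\geq1}(l+1)\Bigl(\Sigma\sum_{r\geq2}18^ra_r^2\Bigr)^l. \]
The inner series converges, so this is at most $K\Sigma$ when $\Sigma$ is small. Lemma \ref{onebody} finishes the proof.
\end{proof}

The lower bound follows the cold spot idea of \cite{La,Se}, which is to look where cards sharing a pile are most common. We count triples as well as pairs, since triples can be detected without regard to sign.

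\begin{theorem}\label{lower}
Let $r=3$, or let $r=2$ and suppose that all piles have the same sign. If $C(r)>\tilde C$, then $t(\varepsilon)\geq C(r)\log n-O(1)$ for each fixed $0<\varepsilon<1$.
\end{theorem}

\begin{proof}
Let $k=\lfloor C(r)\log n\rfloor-c$. By Corollary \ref{window}, it suffices to show that $d_k(n)>1/2$ for some fixed integer $c$ and all large $n$. The constants below do not depend on $c$. For some $\delta>0$ and all large $n$ we have $np_{\max}^k\leq n^{-\delta}$. Fix an integer $D>3+1/\delta$. The chance that some block has more than $D$ cards is at most $\sum_{|w|=k}\ell_w^{D+1}\leq n^{1-\delta D}\to0$.

Let $\kappa$ equal $1$ on $[0,1/3]$ and $0$ on $M=(1/3,2/3)$. On $[2/3,1]$ let it be a polynomial, chosen so that $\kappa$ is orthogonal in $L^2[0,1]$ to all polynomials of degree at most $D$. For $X\in[0,1]^n$ and $1\leq i\leq n-r+1$, put
\[ y_i=\begin{cases}\epsilon\,\kappa(X_i)1_M(X_{i+1})&(r=2),\\ -\kappa(X_i)1_M(X_{i+1})\kappa(X_{i+2})&(r=3),\end{cases} \]
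where $\epsilon$ is the common sign of the piles of $\nu^k$. If $X$ is uniform, then $Ey_i=0$.

Now let $X$ have density $F_{k,n}$. Given the set of labels, $X$ consists of independent uniform variables sorted within blocks. Suppose that all blocks have size at most $D$. If positions $i,\ldots,i+r-1$ are not in one block, then an argument of $\kappa$ is independent of the other variables in $y_i$, and its density is a polynomial of degree less than $D$. So $y_i$ has conditional mean $0$. If they are in one block, condition also on $X_{i+1}=x\in M$. Its neighbors in the block are then independent, with positive polynomial densities $f$ on $(0,x)$ or $(x,1)$, and
\[ \int_0^x\kappa f=\int_0^{1/3}f,\qquad\int_x^1\kappa f=-\int_0^{1/3}f. \]
Here $f(t)$ is a positive multiple of a power of $t$ or of $1-t$, so $\int_0^{1/3}f>0$. Thus $y_i$ has positive conditional mean. There are finitely many cases, so this mean is at least some $c_0>0$.

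Put $H=\sqrt n$ and $\theta=\theta(r)$. The numbers $\pi(z)=p_z^\theta\phi(\theta)^{-|z|}$ form a probability distribution on $\U(H)$. Lemma \ref{tree} with $H'=n$ says that $\sum_z\pi(z)(H/\ell_z)^{\theta-1}\leq K$. So for a fixed $\delta'>0$, the set $\mathcal Z=\{z\in\U(H):\ell_z\geq\delta'H\}$ has $\pi(\mathcal Z)\geq1/2$. Define
\[ \mu_z=\sum_{|w|=k,\,w\succeq z}\ell_w^r=\ell_z^r\phi(r)^{k-|z|}\leq H,\qquad\Lambda=\frac1H\sum_{z\in\mathcal Z}\mu_z^2. \]
Then
\[ \Lambda=\frac{n^\theta\phi(r)^{2k}}{H}\sum_{z\in\mathcal Z}\pi(z)\ell_z^{2r-\theta}\geq K^{-1}n^{(2r-1+\theta)/2}\phi(r)^{2k}\geq K^{-1}\phi(r)^{-2c}. \]
Let $b_i=H^{-1}\sum\mu_z$, summed over $z\in\mathcal Z$ with $\mathrm{dist}(i,I_z)\leq2H$, and let $Y=\sum_ib_iy_i$. Each $b_i$ has a bounded number of terms, and each $z$ occurs for at most $6H$ indices. Hence $\sum b_i^2\leq K\Lambda$. The $y_i$ are bounded and have a bounded range of dependence. So $Y$ has variance at most $K\Lambda$, both for uniform $X$ and for shuffled $X$ given a set of labels with blocks of size at most $D$.

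By the Dvoretzky-Kiefer-Wolfowitz inequality \cite{Ma}, with probability at least $1-2e^{-2}>0.7$ the number of labels in $[0,x]$ is within $H$ of $x$ for all $x\leq n$. On this event the block of each pile $w\succeq z$ starts within $2H$ of $I_z$. If also all blocks have size at most $D$, the conditional mean of $Y$ is at least $c_0Z$, where
\[ Z=\sum_{z\in\mathcal Z}\frac{\mu_z}{H}\sum_{|w|=k,\,w\succeq z}1\{N_w\geq r\}. \]
Since $\Pr(N_w\geq r)\geq\ell_w^r/K$, we have $EZ\geq c_1\Lambda$ with $c_1>0$. The indicators are negatively correlated and their coefficients lie in $[0,1]$, so $\mathrm{Var}\,Z\leq EZ$. By Chebyshev's inequality, the event $Y>c_0c_1\Lambda/4$ has probability at least $0.7-K/\Lambda-o(1)$ after shuffling, and at most $K/\Lambda$ for uniform $X$. Now take $c$ large.
\end{proof}

\begin{cor}\label{where}
Fix $0<\varepsilon<1$.
\begin{enumerate}
\item Suppose that all piles have the same sign and let $r=2$, or that $|\tilde p_2|<\tilde p_3$ and let $r=3$. Then
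\[ t(\varepsilon)=\max(C(r),\tilde C)\log n+O(\log\log n). \]
The error is $O(1)$ if $C(r)>\tilde C$.
\item If $C(s)\leq\tilde C$ for some admissible $s$, then $t(\varepsilon)=\tilde C\log n+O(\log\log n)$. The error is $O(1)$ if $C(s)<\tilde C$ and some longest pile is positive and touches an end of the paintbox.
\item In every case, the limit points of $t(\varepsilon)/\log n$ lie between $\max(C(3),\tilde C)$ and $\max(C(s),\tilde C)$, for each admissible $s$.
\end{enumerate}
\end{cor}

\begin{proof}
Everything follows from Theorems \ref{upper} and \ref{lower} and Corollary \ref{window}, except the last lower bound in part 2. There $\nu^k$ has a positive pile of length $np_{\max}^k$ at one end. When this length exceeds a large constant, the three entries at that end increase with probability above $2/3$, against $1/6$ for a uniform list. So $t(1/2)\geq\tilde C\log n-O(1)$, and Corollary \ref{window} applies.
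\end{proof}

{\bf Example 2} For biased riffle shuffles, $\max(C(2),\tilde C)$ is the constant of \cite{La,Se}. With two piles, both touch an end. So the mixing time is determined to within $O(1)$ unless $C(2)=\tilde C$.

{\bf Example 3} The type $C$ shuffles of \cite[Section 5]{F}, with signs of cards ignored, have $\tilde p_2=0$. So part 1 applies with $r=3$ for all of them. For $m$ equal piles $\theta(3)=5$, and one recovers the mixing time $\frac54\log_mn+O(1)$ of \cite{CO}.

{\bf Example 4} The asymmetric machine with one shelf in \cite{Tr} has a positive pile of length $p$ followed by a negative pile of length $1-p$. We claim that for every $0<p<1$,
\[ t(\varepsilon)=\max(C(3),\tilde C)\log n+O(\log\log n). \]
Let $x\leq1$ be the ratio of the two lengths. Then $|\tilde p_2|=(1-x)/(1+x)$ and $\phi(s)=(1+x^s)/(1+x)^s$. If $x>1/2$, then $|\tilde p_2|<\tilde p_3$ and part 1 applies.

Otherwise take $s=2$ for $x\leq1/3$ and $s=5/2$ for $1/3<x\leq1/2$. The latter is admissible because $(1-x)(1+x)^{3/2}<1.03<1+x^{5/2}$ in that range. From $\phi(s)^4=\phi(s)^2\phi(\theta(s))$ one sees that $C(s)<\tilde C$ is equivalent to
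\[ (1+x^s)^2(1+x^{\theta(s)})<1+x. \]
It suffices to prove this with $2s-1$ in place of $\theta(s)$. The left side is then convex in $x$ and equals $1$ at $0$. So only the right endpoints need checking, and there it is less than $1.29$ and $1.48$ respectively. Thus part 2 applies, and part 3 shows that $C(3)\leq\tilde C$ in this range.

\section{RSK Shape after Iterated Shuffles}\label{shape}

Let $M_\nu$ be the law of the RSK shape under $Q_{\nu,n}$. Let $M(\lambda)=f_\lambda^2/n!$ be Plancherel measure, where $f_\lambda$ counts standard Young tableaux of shape $\lambda$. For equal positive piles, the order of the number of piles needed to make $M_\nu$ close to $M$ was found in \cite{CHW}; see also the chi-square computations in \cite{OW}. The shape after top to random shuffles is treated in \cite{F2} by means of tensor products, a device we use below. The next theorem gives the asymptotic distance for all parameters at once.

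\begin{theorem}\label{rsk}
Put $\tau^2=\sum_{r\geq2}n^r\tilde p_r^{\,2}/r\in[0,\infty]$. As $n\to\infty$, uniformly over all oriented paintboxes,
\[ \|M_\nu-M\|=\mathrm{erf}(\tau/\sqrt8)+o(1). \]
The same therefore holds after $k$ shuffles, uniformly in $k$, with $\tilde p_r^{\,k}$ in place of $\tilde p_r$.
\end{theorem}

\begin{proof}
Given the blocks, the possible recording tableaux correspond to chains of horizontal and vertical strips, one strip for each block. By the Pieri rules, the number with a given shape does not depend on the order of the blocks. Hence $M_\nu$ does not depend on the arrangement of the piles (compare \cite{GO}), and \cite[Theorem 13]{F} gives
\begin{equation}\label{frob}
M_\nu(\lambda)=f_\lambda\tilde s_\lambda=f_\lambda\sum_{\mu\vdash n}\frac{\chi^\lambda_\mu\,\tilde p_\mu}{z_\mu}.
\end{equation}
Here $\chi^\lambda$ is an irreducible character of $S_n$, $z_\mu$ is a centralizer order, $\tilde p_\mu=\prod_i\tilde p_{\mu_i}$, and $\tilde p_1=1$.

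For a partition $\mu$ with $m_r$ parts of size $r$ and none of size $1$, define
\[ \eta_\mu(\lambda)=\frac{n(n-1)\cdots(n-|\mu|+1)}{\prod_r(rn^r)^{m_r/2}}\cdot\frac{\chi^\lambda_{\mu\cup1^{n-|\mu|}}}{f_\lambda}, \]
with $\eta_\mu=0$ if $|\mu|>n$. By the orthogonality relations, these functions are orthogonal in $L^2(M)$ and $E\eta_\mu^2\leq\prod_rm_r!$. Kerov's central limit theorem \cite[Section 6]{IO} states that under $M$ they converge jointly in law to $\prod_rH_{m_r}(\xi_r)$. Here the $\xi_r$ are independent standard normal variables and the $H_m$ are the monic Hermite polynomials. With $x_r=n^{r/2}\tilde p_r/\sqrt r$, equation (\ref{frob}) reads
\begin{equation}\label{chaos}
\frac{M_\nu}{M}=\sum_\mu\eta_\mu\prod_{r\geq2}\frac{x_r^{m_r}}{m_r!}.
\end{equation}

By passing to subsequences, it suffices to treat a sequence of paintboxes along which $\tau$ is bounded or tends to infinity. Suppose first that $\tau\leq L$, and let $y=\sqrt n\,p_{\max}$. For odd $r$ we have $x_r^2\geq y^{2r}/r$, so $y\leq y_0$ for some $y_0\in(0,1)$ depending only on $L$. Since $|\tilde p_r|\leq p_{\max}^{r-3}\tilde p_3$ for $r\geq3$, it follows that $|x_r|\leq Ly_0^{r-3}$ for all $r\geq2$. Thus the series (\ref{chaos}) is bounded in $L^2(M)$ and has uniformly small tails.

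Along a further subsequence each $x_r$ has a limit $x_r^*$, and $\tau^2\to\tau_*^2=\sum_r(x_r^*)^2$. Then $M_\nu/M$ converges in law to
\[ \prod_{r\geq2}\sum_{m\geq0}\frac{(x_r^*)^mH_m(\xi_r)}{m!}=\exp\Bigl(\sum_rx_r^*\xi_r-\frac{\tau_*^2}{2}\Bigr). \]
By uniform integrability, $\|M_\nu-M\|$ tends to the distance between two normal laws of variance $1$ whose means differ by $\tau_*$. This distance is $\mathrm{erf}(\tau_*/\sqrt8)$.

Now suppose that $\tau\to\infty$, and fix $L$. Shrinking all piles by a factor $a\in(0,1]$ gives a paintbox $\nu_a$ with power sums $a^r\tilde p_r$ for $r\geq2$. Its value of $\tau$ is finite and continuous for $a<1/y$ and tends to $0$ with $a$. If $y\geq1$, it tends to infinity as $a\uparrow1/y$. So for large $n$ we can choose $a$ to make it equal to $L$.

Consider the following Markov kernel. Given $\lambda$, draw an independent shape $\lambda^*$ from the law for one positive pile of length $a$. Then choose an irreducible constituent of $\chi^\lambda\chi^{\lambda^*}$, with probability proportional to multiplicity times dimension. The mean of $\chi^\lambda_\mu/f_\lambda$, as a function of $\mu\vdash n$, determines a law on shapes, and equals $\tilde p_\mu$ under $M_\nu$. The kernel multiplies it by $a^r$ for each part $r\geq2$ of $\mu$. So it fixes $M$ and sends $M_\nu$ to $M_{\nu_a}$. Therefore
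\[ \|M_\nu-M\|\geq\|M_{\nu_a}-M\|\to\mathrm{erf}(L/\sqrt8). \]
Letting $L\to\infty$ completes the proof.
\end{proof}

\begin{cor}
For every fixed nondegenerate $\abg$ shuffle, the RSK shape has a cutoff with bounded window at
\[ k=\max\left(\frac{1}{\log(1/|\tilde p_2|)},\ \frac{3}{2\log(1/\tilde p_3)}\right)\log n, \]
where the first entry is read as $0$ if $\tilde p_2=0$.
\end{cor}

\begin{proof}
At this value the larger of $n^2|\tilde p_2|^{2k}$ and $n^3\tilde p_3^{\,2k}$ equals $1$, and both decrease geometrically in $k$. The remaining terms of $\tau^2$ are controlled by $|\tilde p_r|\leq\tilde p_3^{\,r/3}$ for $r\geq3$.
\end{proof}

\end{document}
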